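\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,bm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\kk{\Bbbk}
\def\inv{^{-1}}
\def\la{\lambda}
\def\bla{{\bm\lambda}}
\def\eps{\varepsilon}
\def\capp{\mathord{\cap}}
\def\cupp{\mathord{\cup}}
\def\aW{\widehat W}
\def\cW{\mathcal W}
\def\cWg{\mathcal W_{\rm gen}}
\def\cP{\mathcal P}
\def\cB{\mathcal B}
\def\cT{\mathcal T}
\def\hS{\widehat S}
\def\ph{{}^p h}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
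\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rad}{rad}

\title[Modular representations of cyclotomic BMW algebras]
{Cyclotomic Birman--Wenzl--Murakami algebras:\\
Modular decomposition numbers and Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the decomposition numbers and the simple characters of the
cyclotomic Birman--Wenzl--Murakami algebras at a root of unity in odd
characteristic $p$, when the cyclotomic parameters lie in a $q^2$--orbit that
is stable under inversion. The answer is given by $p$--Kazhdan--Lusztig
polynomials of affine types $B$, $C$ and $D$. It comes from an action of affine
tangles on singular Soergel bimodules. We prove the same result for cyclotomic
Nazarov--Wenzl algebras with parameters in $\mathbb F_p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

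This paper concerns the representations of affine and cyclotomic
Birman--Wenzl--Murakami (BMW) algebras over fields of positive characteristic.

\subsection{Background}
The affine BMW algebra $\aW_n$ is spanned by framed $(n,n)$--tangles in a
thickened annulus, subject to Kauffman's skein relations \cite{GH}. It depends
on parameters $\rho$, $q$ and $\delta_j$ ($j\ge0$). It is generated by crossings
$g_i^{\pm1}$, cup--caps $e_i$, and an invertible element $y_1$ that winds the
first strand around the hole. H\"aring-Oldenburg \cite{HO} defined the
cyclotomic BMW algebra $W_{n,r}$ by imposing the further relation
\[
(y_1-u_1)(y_1-u_2)\cdots(y_1-u_r)=0.
\]
Goodman and Hauschild Mosley \cite{GHM1,GHM2} and Wilcox and Yu \cite{WY} proved
that for admissible parameters $W_{n,r}$ is free of rank $r^n(2n-1)!!$. It is
moreover cellular, with cell modules $\Delta_n(\bla)$ indexed by the
$r$--multipartitions of $n,n-2,\dots$, and its simple modules have been
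classified \cite{RX,RSi}.

The classification gives labels for the simple modules, but not their
dimensions or characters. To find these one needs the decomposition numbers
$[\Delta_n(\bla):L]$. For the cyclotomic Hecke algebra, which is the quotient of
$W_{n,r}$ by the $e_i$, Ariki \cite{Ar} computed the decomposition numbers in
characteristic zero. In characteristic $p$, Elias and Losev \cite{EL} expressed
them by $p$--Kazhdan--Lusztig polynomials of affine type $A$. Our aim is a BMW
counterpart of the second result.

\subsection{The parameters}
Throughout, $\kk$ is an algebraically closed field of odd characteristic $p$.
We consider admissible parameters in $\kk$ for which $q^2$ has finite order
$\ell\ge2$. The principal case is
\begin{equation}\label{eq:orbit}
u_iu_j\in q^{2\Z}\qquad(1\le i,j\le r).
\end{equation}
This says that the $u_i$ lie in a single $q^2$--orbit, as in \cite{EL}, and that
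the orbit is stable under inversion. (If the $u_i$ lie in a single orbit that is
not stable, then counting Jucys--Murphy eigenvalues in that orbit shows that
cell modules of multipartitions of different sizes have no common composition
factor.) For the ordinary BMW algebra, \eqref{eq:orbit} means that
$\rho\in\pm q^{\Z}$.

The proof applies to a larger class of \emph{paired} parameters, which may meet
several orbits; see Definition \ref{def:paired}. We do not treat unpaired
parameters or characteristic $2$.

\subsection{Results}
To paired parameters we attach an integer $N$, an affine reflection group $\cW$
acting on $\Z^N$, a finite reflection subgroup $\cWg$, and a map
$\bla\mapsto\la$ from multipartitions to $\Z^N$. All of these are explicit.
Under \eqref{eq:orbit} the group $\cW$ has type $\widetilde B_N$,
$\widetilde C_N$ or $\widetilde D_N$. For $\mu,\xi\in\Z^N$, let $\ph_{\mu,\xi}$
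be the value at $1$ of the corresponding $p$--Kazhdan--Lusztig polynomial of
$\cW$.

Our main result, Theorem \ref{thm:main}, labels the simple $W_{n,r}$--modules
$L_n(\xi)$ by certain points $\xi\in\Z^N$ and states that
\[
[\Delta_n(\bla):L_n(\xi)]=\sum_{w\in\cWg}\sgn(w)\;\ph_{w\la,\,\xi}.
\]
Their dimensions are the solution of the unitriangular system
\[
\sum_\xi \ph_{\mu,\xi}\,\dim L_n(\xi)
=\#\{\text{lattice paths of length $n$ from $0$ to $\mu$}\},
\]
and a refinement of this system gives their characters. No inequality between
$p$, $\ell$, $n$ and $r$ is assumed. Theorem \ref{thm:degenerate} is the same
statement for the cyclotomic Nazarov--Wenzl algebras.

The paper is organized as follows. In Section \ref{sec:model} we let affine
tangles act on a ring of functions on lattice paths. The model comes in two
types, $C$ and $B$. In Section \ref{sec:full} we prove that in type $C$ every
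endomorphism that respects endpoints of paths comes from tangles, and that this
holds integrally. In Section \ref{sec:soergel} we complete the model at a
$\kk$--point and identify it with a sum of singular Soergel bimodules. We also
show that in type $B$, for large $N$, tangles give every endomorphism modulo the
radical. Each indecomposable summand therefore yields a simple $\aW_n$--module.
In Section \ref{sec:main} we write the cell modules as alternating sums of
stalks and deduce the main theorem. The last section carries the argument over
to the degenerate algebras.

\subsection{Related work}
Over $\mathbb C$, decomposition numbers of cyclotomic Nazarov--Wenzl algebras
have been obtained from parabolic category $\mathcal O$ in
\cite{ES,RSo2,GR,RSo3}. For $r=1$, Schur--Weyl duality connects the problem with
tilting modules \cite{DT,RSo1}. In particular, a $p$--Kazhdan--Lusztig formula
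for the Brauer algebra follows from \cite{DT} and \cite{RW}. The papers
\cite{BSW,GRS2,GRSW} relate the affine Brauer category to the categorified
iquantum groups of \cite{BWW}; we do not use them. We know of no earlier
formula for the decomposition numbers in positive characteristic at arbitrary
level $r$.

Several of our techniques are adapted from other settings. The operators of
Section \ref{sec:model} are a version of the seminormal forms of
\cite{Na,LR,OR,RX}, normalized so as to extend the Demazure--Lusztig operators
\cite{Lu}. A type $A$ precedent for Theorem \ref{thm:full} is the work of Cautis
and Kamnitzer on annular webs \cite{CK}. Our proof follows the plan of
Libedinsky's light leaves \cite{Li} and Elias's light ladders \cite{El}, and it
uses localization at one root at a time as in \cite{Fi}. Singular Soergel
bimodules are due to Williamson \cite{Wi}, and we use them in the form given by
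Abe \cite{Ab1,Ab2}.

\section{A path model for affine tangles}\label{sec:model}

\subsection{The affine Kauffman category}
Put $\kappa=q-q\inv$. Our ground rings are commutative, with $\rho$, $q$ and
$\kappa$ invertible, and $\delta_0$ is defined by
$\kappa(\delta_0-1)=\rho-\rho\inv$. We do not assume that $\delta_0$ is
invertible.

\begin{definition}[\cite{GRS1}]
The \emph{affine Kauffman category} is the linear strict monoidal category
generated by one object, by morphisms $\capp:2\to0$ and $\cupp:0\to2$, and by
invertible morphisms $g:2\to2$ and $y:1\to1$. Write $e=\cupp\capp$, and let a
subscript $k$ mean that there are $k-1$ identity strands on the left. The
relations are:
\begin{enumerate}
\item[(K1)] $\capp_1\cupp_2=1=\capp_2\cupp_1$;
\item[(K2)] $g-g\inv=\kappa(1-e)$ and $\capp\cupp=\delta_0$;
\item[(K3)] $\capp g=\rho\inv\capp$ and $g\cupp=\rho\inv\cupp$;
\item[(K4)] $\capp_1g_2^{\pm1}=\capp_2g_1^{\mp1}$;
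\item[(K5)] $g_1g_2g_1=g_2g_1g_2$;
\item[(K6)] $gy_1g=y_2$, $\ \capp y_1y_2=\capp$ and $y_1y_2\cupp=\cupp$.
\end{enumerate}
\end{definition}

Relations (K3) and (K4) are obtained from the ones listed in \cite{GRS1} by
bending a strand. We call any morphism of the category a \emph{tangle}, so that
linear combinations are allowed.

\begin{theorem}[\cite{GH,GRS1}]\label{thm:GH}
When the closed curves $\capp y_1^j\cupp$ at the left edge of a diagram are
evaluated as scalars $\delta_j$, the endomorphism algebra of the object $n$
becomes the affine BMW algebra $\aW_n$, with generators $g_i^{\pm1}$, $e_i$ and
$y_1^{\pm1}$.
\end{theorem}

\subsection{Paths and their values}
Fix $N\ge1$ and one of two \emph{types}, $C$ or $B$. Let
\[
S=\Z[q^{\pm1},\kappa\inv,z_1^{\pm1},\dots,z_N^{\pm1}],
\]
where $q$ and the $z_i$ are indeterminates. In type $B$ we also invert the
elements $z_iq^{2k}+1$ for $k\in\Z$. In both types $S$ is a unique factorization
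domain. Define $\rho$ and two polynomials $P$ and $\gamma$ by
\[
\begin{array}{llll}
\text{type } C:&\rho=-q^{2N+1},&P(T)=T^2-q^{-2},&\gamma(T)=T^{N-1};\\[2pt]
\text{type } B:&\rho=q^{2N},&P(T)=T^2+\kappa T-1,&\gamma(T)=T^{N-1}(T+q).
\end{array}
\]

The \emph{neighbors} of $\mu\in\Z^N$ are the points $\mu\pm\eps_i$. In type $B$,
$\mu$ is also its own neighbor, and the edge $(\mu,\mu)$ is called a
\emph{loop}. Each directed edge has a \emph{value}:
\[
y(\mu,\mu\pm\eps_i)=q\,(z_iq^{2\mu_i})^{\pm1},\qquad y(\mu,\mu)=1.
\]
Thus $y(\nu,\mu)=y(\mu,\nu)\inv$. Put $F_\mu(T)=\prod_\nu(T-y(\mu,\nu))$, the
product being over the neighbors of $\mu$. Its roots are distinct, and their
product is $q^{2N}$. If $y=y(\mu,\nu)$, then
\begin{equation}\label{eq:F}
F_\nu(T)\,(T-y)(T-q^2y\inv)=F_\mu(T)\,(T-q^2y)(T-y\inv).
\end{equation}
For $\nu\ne\mu$, differentiating at $T=y\inv$ gives
\begin{equation}\label{eq:Fprime}
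\frac{\kappa\,F_\nu'(y\inv)}{y\,F_\mu(y\inv)}=\frac{qy^2-q\inv}{1-y^2}.
\end{equation}
Set
\[
c(\mu,\nu)=\frac{\gamma(y)}{F_\mu'(y)},\qquad
\varpi(\mu,\nu)=\frac{c(\mu,\nu)}{c(\nu,\mu)}.
\]
When $\mu$ is fixed we index its neighbors by the roots $y$ of $F_\mu$, and
write $c(y)$ and $\varpi(y)$.

\begin{lemma}\label{lem:bubble}
For every $\mu$, with $y$ running over the roots of $F_\mu$,
\[
\kappa\sum_y\frac{\varpi(y)\,T}{T-y}-\frac{\kappa T^2}{T^2-1}+\rho\inv
=\frac{\rho\,P(T)}{T^2-1}\prod_y\frac{T-y\inv}{T-y}.
\]
\end{lemma}

\begin{proof}
Both sides are regular at infinity, have only simple poles, and equal $\rho\inv$
at $T=0$. At $T=-1$ both residues are $\kappa/2$. At $T=1$ both are $-\kappa/2$
in type $C$, and both are $\kappa/2$ in type $B$, where $\varpi(1)=1$. By
\eqref{eq:Fprime}, equality of the residues at a root $y\ne1$ amounts to
\[
\gamma(y)\,y^2(q\inv-qy^2)=\gamma(y\inv)\,\rho\,q^{-2N}(-y)^{\deg F_\mu}P(y),
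\]
and this holds in both types.
\end{proof}

\subsection{The action of tangles}
A \emph{path} of length $m$ is a sequence $t=(t_0,\dots,t_m)$ of successive
neighbors with $t_0=0$. Its \emph{steps} are the vectors $t_k-t_{k-1}$. Let
$\cP_m(\la)$ be the set of paths of length $m$ that end at $\la$. We define
operators on functions on paths, with values in the fraction field of $S$.
Matrices are written so that $(Xf)(t)=\sum_{t'}X_{t,t'}f(t')$.

The operator $y_k$ is multiplication by the function $y_k(t)=y(t_{k-1},t_k)$. A
path is determined by its sequence of values. Caps and cups act by
\begin{align*}
(\capp f)(\dots,\mu,\dots)&=\sum_\nu c(\mu,\nu)\,f(\dots,\mu,\nu,\mu,\dots),\\
(\cupp f)(\dots,\mu,\nu,\mu',\dots)&=\delta_{\mu,\mu'}\,c(\nu,\mu)\inv f(\dots,\mu,\dots).
\end{align*}
The crossing $g$ changes only the middle point of a piece $(\mu,\nu,\mu')$ of a
path. Suppose first that $\mu'\ne\mu$, and let $(y_1,y_2)$ be the values of the
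piece. Let $t^*$ be the path with the two steps interchanged, and put
\[
(gf)(t)=qf(t)+b(y_1,y_2)\,\bigl(f(t^*)-f(t)\bigr),\qquad
b(y_1,y_2)=\frac{q\inv y_2-qy_1}{y_2-y_1}.
\]
If the two steps are equal, then $y_2=q^2y_1$ and $b=0$. Otherwise $t^*$ has
values $(y_2,y_1)$, and $g$ is the Demazure--Lusztig operator.

The \emph{closed} pieces $(\mu,\nu,\mu)$ are indexed by the roots of $F_\mu$. On
them we put
\[
g_{y,y'}=\kappa\,\frac{\delta_{y,y'}-e_{y,y'}}{1-yy'}.
\]
This makes sense except when $y=y'=1$ in type $B$. There we write
$F_\mu=(T-1)G$ and put
\[
g_{1,1}=1+\kappa\bigl(N-G'(1)/G(1)\bigr).
\]

\begin{proposition}\label{prop:relations}
The operator $g$ is invertible, and relations {\rm(K1)--(K6)} hold.
\end{proposition}

\begin{proof}
Operators on disjoint sets of strands commute. Relation (K1) and the last two
relations of (K6) are immediate. Letting $T\to\infty$ in Lemma \ref{lem:bubble}
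gives $\capp\cupp=\delta_0$. Put $\bar g=g-\kappa(1-e)$. Comparing entries, and
using $e_{1,1}=1$ in type $B$, we get
\begin{equation}\label{eq:dot}
y_2\bar g=gy_1,\qquad \bar gy_2=y_1g.
\end{equation}

\emph{Relation} (K3). Both halves say that for each root $y$ of $F_\mu$,
\[
g_{y,y}=\rho\inv+\kappa\sum_{y'\ne y}\frac{\varpi(y')}{1-yy'}.
\]
For $y\ne1$ this is Lemma \ref{lem:bubble} at $T=y\inv$, where the right side of
the lemma vanishes. In type $B$, put $H(T)=T^{2N}G(T\inv)/G(T)$. The lemma reads
\[
\rho\inv+\kappa\sum_{y'\ne1}\frac{\varpi(y')\,T}{T-y'}
=H(T)+\kappa T\,\frac{H(T)-1}{T^2-1}.
\]
At $T=1$ the right side is $1+\kappa H'(1)/2=g_{1,1}$, as required.

\emph{The inverse of $g$.} On pieces that are not closed, $g\bar g=1$ because
$b(y_1,y_2)+b(y_2,y_1)=q+q\inv$. By (K3), $g$ commutes with $e$, hence with
$\bar g$. By \eqref{eq:dot}, $g\bar g$ then commutes with $y_2$, so it is
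diagonal on closed pieces. It fixes $\cupp$, since
$\rho\inv(\rho\inv-\kappa(1-\delta_0))=1$, and $\cupp$ is non--zero on every
closed piece. Hence $\bar g=g\inv$. This completes (K2) and (K6).

\emph{Relation} (K4). Put $Z=\capp_1g_2-\capp_2\bar g_1$. By \eqref{eq:dot} and
(K1), each of the operators $X=\capp_1g_2$ and $X=\capp_2\bar g_1$ satisfies
$y_1X-Xy_2=\kappa y_1(\capp_1-\capp_2)$. So $y_1Z=Zy_2$. A non--zero entry of $Z$
must therefore have row $(\mu,\mu+s)$ and column
$(\mu,\mu+s',\mu+s+s',\mu+s)$, where $s'\ne\pm s$ or $s=s'=0$.

If $s=s'=0$ the entry vanishes, because $g_{1,1}=\bar g_{1,1}$. Otherwise put
$x=y(\mu,\mu+s)$ and $y=y(\mu,\mu+s')$. The entry is
\[
\gamma(y)\left(\frac{b(y\inv,x)}{F_\mu'(y)}-\frac{b(x,y)}{F_{\mu+s}'(y)}\right),
\]
and it vanishes because, by \eqref{eq:F},
\[
\frac{F_{\mu+s}'(y)}{F_\mu'(y)}=\frac{(y-q^2x)(xy-1)}{(y-x)(xy-q^2)}
=\frac{b(x,y)}{b(y\inv,x)}.
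\]
The other half of (K4) follows from this one by (K1) and (K2).

\emph{Relation} (K5). Now put $Z=g_1g_2g_1-g_2g_1g_2$. The relations proved so
far imply $g_ig_je_i=e_je_i=e_jg_ig_j$ for $\{i,j\}=\{1,2\}$. Hence
$Ze_1=Ze_2=0$, and
\[
Z+\bar g_2Z\bar g_1=\kappa\bigl(g_1g_2(1-e_1)-(1-e_2)g_1g_2\bigr)=0.
\]
Thus $g_2Zg_1=-Z$, and in the same way $g_1Zg_2=-Z$. From \eqref{eq:dot} we get
\[
Zy_1=y_3\,\bar g_2\bar g_1Z\bar g_2\bar g_1=y_3Z.
\]
Since $y_{k+1}=g_ky_kg_k$, it follows that $Zy_2=y_2Z$ and $Zy_3=y_1Z$. So
$Z_{t,t'}$ can be non--zero only if the three values of $t'$ are those of $t$ in
reverse order. In particular each row of $Z$ has at most one non--zero entry.

If two consecutive steps of $t'$ form a closed piece, then $Ze_i=0$ shows that
$Z_{t,t'}=0$. If not, then reversing the order of the steps preserves their
values only when the non--zero steps lie in different coordinates. If at most
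one step is zero, then $g_1$ and $g_2$ act on the six reorderings as
Demazure--Lusztig operators, which satisfy the braid relation \cite{Lu}. There
remains the diagonal entry $\zeta$ with steps $(0,s,0)$. In the equation
$g_2Z=-Z\bar g_1$, take the row with steps $(0,0,s)$ and the column with steps
$(0,s,0)$. That row of $Z$ is zero, so $b(1,y)\,\zeta=0$, where $y$ is the value
of $s$. Hence $\zeta=0$.
\end{proof}

\subsection{Integrality}
Let $\cB_m$ be the $S$--algebra of functions on paths of length $m$ generated by
$y_1^{\pm1},\dots,y_m^{\pm1}$.

\begin{lemma}\label{lem:integral}
Every tangle $m\to m'$ maps $\cB_m$ into $\cB_{m'}$.
\end{lemma}

\begin{proof}
By \eqref{eq:F} and division by a monic polynomial, the coefficients of
$F_{t_k}$, as functions of $t$, lie in $\cB_k$. For $j\in\Z$, the sum
$\sum_y\gamma(y)y^j/F_\mu'(y)$ is a polynomial over $S$ in the coefficients of
$F_\mu$. This proves the lemma for caps. The function $\cupp_k1$ is obtained by
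substituting $T=y_{k+1}$ in the polynomial $F_{t_k}(T)/(T-y_k\inv)$ and dividing
by $\gamma(y_{k+1})$. The last function takes finitely many values, all of them
units of $S$, so it is invertible in the algebra. This proves the lemma for
cups.

We claim that $g1=q$ for the constant function $1$. Only closed pieces need to
be checked. We have $\sum_{y'}c(y')/(T-y')=\gamma(T)/F_\mu(T)$. So at a root
$y=y(\mu,\nu)\ne1$, equation \eqref{eq:Fprime} gives
\[
(g1)(y)=\frac{\kappa}{1-y^2}-\frac{\kappa F_\nu'(y\inv)}{yF_\mu(y\inv)}=q.
\]
At the loop in type $B$, the same partial fraction expansion gives
\[
(g1)(1)=g_{1,1}-\kappa\left(\frac{\gamma'(1)}{\gamma(1)}-\frac{G'(1)}{G(1)}\right)
=1+\frac{\kappa q}{1+q}=q.
\]
Now $g_k$ commutes with $y_ky_{k+1}$ and with $y_j$ for $j\ne k,k+1$. By
\eqref{eq:dot} and induction on the degree, it sends the non--negative powers of
$y_k$ and of $y_{k+1}$ into $\cB_m$. So $g_k$ preserves $\cB_m$, and by (K2) so
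does $g_k\inv$.
\end{proof}

Thus $\cB_n$ is a module for $\aW_n$ over $S$, with
$\delta_j=\sum_y\varpi(y)y^j$, summed over the roots of $F_0$.

\section{Stalks and the fullness theorem}\label{sec:full}

Tangles do not change the endpoint of a path. So the \emph{stalk}
\[
M_m(\la)=\{\,f|_{\cP_m(\la)}:f\in\cB_m\,\}
\]
is a quotient $\aW_m$--module of $\cB_m$. Let $D_m(\la)=\Hom_S(M_m(\la),S)$. We
regard its elements as functionals $f\mapsto\sum_t\varphi(t)f(t)$ on $\cB_m$,
with coefficients $\varphi(t)$ in the fraction field of $S$. If $\psi$ is a
functional on paths ending at a neighbor of $\la$, let $\psi\cdot[\la]$ be the
functional with the same coefficients on the paths extended to $\la$. Write
$|\la|=\sum_i|\la_i|$, and $\|\la\|$ for the Euclidean norm.

\subsection{Walls}
The \emph{roots} of $S$ are the following prime elements $\alpha$. Each has a
\emph{wall} $H_\alpha\subset\R^N$.
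\begin{enumerate}
\item[(a)] $z_iz_j^{\pm1}q^{2k}-1$, for $i<j$ and $k\in\Z$, with wall
$x_i\pm x_j=k$.
\item[(b)] $z_iq^{2k}-1$, and in type $C$ also $z_iq^{2k}+1$, for $k\in\Z$, with
wall $x_i=k$.
\item[(c)] In type $B$ only: $z_iq^{2k}-1$, for $k\in\frac12+\Z$, with wall
$x_i=k$.
\end{enumerate}
Let $\sigma_\alpha$ be the orthogonal reflection in $H_\alpha$. The following
facts can be read off from the definition of the values.
\begin{enumerate}
\item[(W1)] $\sigma_\alpha$ preserves $\Z^N$ and its edges, and
$y(\sigma_\alpha\mu,\sigma_\alpha\nu)\equiv y(\mu,\nu)\pmod\alpha$.
\item[(W2)] For distinct neighbors $\nu,\nu'$ of $\la$, the difference
$y(\nu,\la)-y(\nu',\la)$ is a unit times a product of distinct roots. It is
divisible by $\alpha$ exactly when $\nu'=\sigma_\alpha\nu$ and either
$\la\in H_\alpha$ or $\la\in\{\nu,\nu'\}$. The second case occurs only for roots
of kind (c).
\item[(W3)] An edge has its ends strictly on opposite sides of $H_\alpha$ only
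if $\alpha$ is of kind (c) and $\sigma_\alpha$ exchanges the ends.
\end{enumerate}

\subsection{A basis of the stalk}
Fix a total order $\prec$ on $\Z^N$ such that $\|\nu'\|<\|\nu\|$ implies
$\nu'\prec\nu$. Compare two paths in $\cP_m(\la)$ at the last place where they
differ. Define
\[
f_t=\prod_{k=1}^m\ \prod_{\nu\prec t_{k-1}}\bigl(y_k-y(\nu,t_k)\bigr)\in M_m(\la),
\]
where the inner product is over neighbors $\nu$ of $t_k$. Then $f_t(t)\ne0$, and
$f_t(t')=0$ for $t'\prec t$.

Call $\varphi\in D_m(\la)$ a \emph{leaf} for $t$ if $\varphi(t')=0$ for all
$t'\succ t$ and $\varphi(t)f_t(t)$ is a unit. Suppose that every $t$ has a leaf.
Then the pairing matrix between the leaves and the $f_t$ is triangular with
units on the diagonal. So the $f_t$ are a basis of $M_m(\la)$ and the leaves are
a basis of $D_m(\la)$. The same applies over any localization of $S$.

\begin{proposition}\label{prop:stalk}\
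\begin{enumerate}
\item The $f_t$ form an $S$--basis of $M_m(\la)$. The $y_k$ act triangularly on
it, with diagonal entries $y_k(t)$.
\item Let $\alpha$ be a root with $\|\sigma_\alpha\la\|\le\|\la\|$. If
$f\in\cB_m$ vanishes on $\cP_m(\sigma_\alpha\la)$, then its image in $M_m(\la)$
is divisible by $\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a root $\alpha$, write $\sigma=\sigma_\alpha$, and work at first over the
local ring $S_{(\alpha)}$. We prove by induction on $m$ that every path has a
leaf, and that
\begin{enumerate}
\item[$(*)$] if $\|\sigma\la\|\le\|\la\|$, then each $\psi\in D_m(\la)$ is
congruent modulo $\alpha$, as a functional on $\cB_m$, to some
$\psi'\in D_m(\sigma\la)$.
\end{enumerate}
Both are clear for $m=0$.

By (W2), the values of the edges into $\la$ are distinct modulo $\alpha$, except
for some disjoint pairs of neighbors $\sigma\nu\prec\nu$. The following
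functionals belong to $D_m(\la)$:
\begin{enumerate}
\item[(i)] $\psi\cdot[\la]$, where $\nu$ is any neighbor and
$\psi\in D_{m-1}(\nu)$;
\item[(ii)] $\alpha\inv(\psi\cdot[\la]-\psi'\cdot[\la])$, where
$\sigma\nu\prec\nu$ is one of the pairs, $\psi\in D_{m-1}(\nu)$, and $\psi'$ is
given by $(*)$.
\end{enumerate}
Taking $\psi$ to be a leaf, we obtain a leaf for every path of length $m$. In
particular these functionals span $D_m(\la)$, and it is enough to check $(*)$
for them. We may assume that $\sigma\la\ne\la$.

In (i), if $\nu\ne\sigma\la$, then $\|\sigma\nu\|\le\|\nu\|$ by (W3), and
$\psi\cdot[\la]\equiv\psi'\cdot[\sigma\la]$ by (W1). If $\nu=\sigma\la$, then
$y(\nu,\la)\equiv1$, and $\psi\cdot[\la]\equiv\psi\cdot[\sigma\la]$. Since
$\la\notin H_\alpha$, case (ii) occurs only with $\nu=\la$ and
$x=y(\sigma\la,\la)\equiv1$. Compare this functional with
$\alpha\inv(\psi\cdot[\sigma\la]-\psi'\cdot[\sigma\la])\in D_m(\sigma\la)$. On
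$fy_m^j$, with $f\in\cB_{m-1}$, their difference is
\[
\alpha\inv(x^j-1)\bigl(x^{-j}\psi(f)-\psi'(f)\bigr),
\]
which is divisible by $\alpha$. This completes the induction.

So the $f_t$ are a basis over $S_{(\alpha)}$ for each root $\alpha$. They are
also a basis over the localization at any other prime element, since there the
$f_t(t)$ are units. As $S$ is the intersection of all these local rings, they
are a basis over $S$. Triangularity of the $y_k$ follows from the supports of
the $f_t$. In the situation of (2), $(*)$ shows that every coordinate of $f$ in
this basis is divisible by $\alpha$.
\end{proof}

\subsection{Alternating functionals}
Let $d=|\la|$. The paths in $\cP_d(\la)$ have no loops and no closed pieces, so
the $g_k$ act on functions on $\cP_d(\la)$ through the Hecke algebra. The
\emph{columns} of $\la$ are the sets
\[
J_c=\{j:|\la_j|\ge c\}\qquad(c\ge1).
\]
A composition $\beta$ of $d$ cuts $\{1,\dots,d\}$ into consecutive
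\emph{blocks}. A functional $\varphi$ on $\cP_d(\la)$ is
\emph{$\beta$--alternating} if $\varphi\circ g_k=-q\inv\varphi$ whenever $k$ and
$k+1$ lie in one block.

\begin{lemma}\label{lem:alternating}\
\begin{enumerate}
\item If there is a non--zero $\beta$--alternating functional on $\cP_d(\la)$,
then $\sum_{j\in J}|\la_j|\le\sum_a\min(\beta_a,|J|)$ for every set $J$ of
coordinates.
\item Suppose that $\beta$ lists the sizes of the columns of $\la$, in any
order. Then the $\beta$--alternating functionals form a line, and those in
$D_d(\la)$ are the $S$--multiples of
\[
\partial_{\la,\beta}:f\longmapsto\sum_t\frac{f(t)}{\prod(y_k(t)-y_l(t))}.
\]
Here $t$ runs over the paths whose steps in each block use exactly the
coordinates of the corresponding column, and the product is over the pairs
$k<l$ in a common block.
\item For two such orders $\beta$ and $\beta'$, there is an invertible tangle
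$U$ with $\partial_{\la,\beta'}=\partial_{\la,\beta}\circ U$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the formula for $g$, the condition $\varphi\circ g_k=-q\inv\varphi$ says that
$\varphi(t)$ changes sign when steps $k$ and $k+1$ are interchanged. So a path in
the support of $\varphi$ uses each coordinate at most once in each block. This
gives (1).

In (2), the inequality of (1) is an equality for $J=J_c$. Hence a block of size
$|J_c|$ uses exactly the coordinates in $J_c$, and $\varphi$ is proportional to
$\partial_{\la,\beta}$. This functional is a product of divided difference
operators followed by an evaluation. So it lies in $D_d(\la)$, and it takes the
value $\pm1$ on a product of staircase monomials. This proves (2).

For (3), let $U$ be the positive braid that permutes the blocks, keeping the
strands of each block parallel. It intertwines the $g_k$ inside corresponding
blocks. So composition with $U$ is an isomorphism between the two free modules
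of rank one described in (2). Multiply $U$ by a suitable unit.
\end{proof}

\subsection{Leaves made of tangles}
Let $\cT_m(\la)\subseteq D_m(\la)$ be the set of functionals
$\partial_{\la,\beta}\circ U$, where $U:m\to|\la|$ is a tangle. It does not
depend on $\beta$. Any $\varphi\in D_m(\la)$ can be written uniquely as
$\sum_\nu\varphi^\nu\cdot[\la]$, where $\varphi^\nu$ is a functional on
$\cP_{m-1}(\nu)$ with coefficients in the fraction field.

\begin{lemma}\label{lem:lift}
Let $\nu\ne\la$ be a neighbor of $\la$. There is $\varphi\in\cT_{|\nu|+1}(\la)$
such that $\varphi^{\nu'}=0$ for $\nu'\succ\nu$ and, for some $\beta'$ and up to
a unit,
\[
\varphi^\nu=\partial_{\nu,\beta'}\Big/\prod_{\nu'\prec\nu}\bigl(y(\nu,\la)-y(\nu',\la)\bigr).
\]
\end{lemma}

\begin{proof}
It suffices to find $\varphi$ with $\varphi^{\nu'}=0$ for $\|\nu'\|>\|\nu\|$, and
with the product taken over all $\nu'\ne\nu$ such that $\|\nu'\|\le\|\nu\|$. We
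can then compose with $y_{|\nu|+1}-y(\nu',\la)$ for each $\nu'\succ\nu$ of the
same norm as $\nu$. Let $i$ be the coordinate in which $\nu$ and $\la$ differ,
and let $d=|\la|$.

\emph{Case 1: $|\nu|=d-1$.} Let $c=|\la_i|$, choose $\beta$ with the column
$J_c$ last, and take $\varphi=\partial_{\la,\beta}$. Its non--zero components
belong to the neighbors obtained by shortening a coordinate in $J_c$. These are
exactly the neighbors of norm at most $\|\nu\|$. The formula for $\varphi^\nu$
follows from the definition of $\partial_{\la,\beta}$, with $\beta'$ obtained by
lowering the last part of $\beta$ by one.

\emph{Case 2: $|\nu|=d+1$.} Let $c=|\la_i|+1$, let $J=J_c$ be the corresponding
column of $\la$, and let $k=|J|\ge0$. Choose $\beta$ with $J$ last, and let
$\beta'$ be obtained by raising the last part to $k+1$. Then $\beta'$ lists the
column sizes of $\nu$. Put
\[
U=\sum_{a=0}^k(-q)^{-a}g_dg_{d-1}\cdots g_{d-a+1},\qquad
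\varphi=\partial_{\la,\beta}\circ\capp_{d+1}\circ U.
\]
If $|\nu'|=d+1$, then $\varphi^{\nu'}=c(\la,\nu')\,\psi_{\nu'}$ with
$\psi_{\nu'}=(\partial_{\la,\beta}\cdot[\nu'])\circ U$. In the Hecke algebra, the
antisymmetrizer on the $k$ strands of the last block, multiplied by $U$, is the
antisymmetrizer on $k+1$ strands. Therefore $\psi_{\nu'}$ is
$\beta'$--alternating.

The neighbors of norm greater than $\|\nu\|$ are those obtained by lengthening a
coordinate in $J$. For such a neighbor $\nu'$,
\[
\sum_{j\in J}|\nu'_j|=1+\sum_a\min(\beta'_a,k),
\]
so $\psi_{\nu'}=0$ by Lemma \ref{lem:alternating}(1).

By Lemma \ref{lem:alternating}(2), $\psi_\nu$ is a multiple of
$\partial_{\nu,\beta'}$. To find the multiple, take the coefficient of a path
whose last block begins with the step in coordinate $i$. This step has to move
$k$ places, so only the term $a=k$ contributes, and each of its factors
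contributes an off--diagonal entry. Let $y=y(\la,\nu)$, and for $j\in J$ let
$x_j$ be the value of the last step in coordinate $j$. The entries in question
are
\[
b(x_j,y)=q\inv\,\frac{y-q^2x_j}{y-x_j}.
\]
Hence $\psi_\nu=\prod_{j\in J}(y-q^2x_j)\,\partial_{\nu,\beta'}$ up to a unit.
The $q^2x_j$ are the values of the edges from $\la$ to the neighbors of norm
greater than $\|\nu\|$. So this product cancels exactly the unwanted factors in
the denominator of $c(\la,\nu)=\gamma(y)/F_\la'(y)$. Finally, $\gamma(y)$ is a
unit, and reversing edges changes differences of values only by units.
\end{proof}

\begin{proposition}\label{prop:leaves}
Every path $t\in\cP_m(\la)$ without loops has a leaf in $\cT_m(\la)$.
\end{proposition}

\begin{proof}
Use induction on $m$, the case $m=0$ being trivial. Let $\nu=t_{m-1}$, and take
$\varphi$ and $\beta'$ from Lemma \ref{lem:lift}. The path
$(t_0,\dots,t_{m-1})$ has a leaf $\partial_{\nu,\beta'}\circ U$. Since
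$(\varphi\circ(U\otimes1))^{\nu'}=\varphi^{\nu'}\circ U$ for all $\nu'$, the
functional $\varphi\circ(U\otimes1)$ is a leaf for $t$.
\end{proof}

Let $E_n$ be the algebra of those $S$--linear endomorphisms $X$ of $\cB_n$ for
which $X_{t',t''}=0$ unless $t'$ and $t''$ have the same endpoint. Composing
$X\otimes1^{\otimes n}$ with $n$ nested caps gives a functional
$X^\flat\in D_{2n}(0)$. By (K1), the map $X\mapsto X^\flat$ is an isomorphism of
$S$--modules, whose inverse is given by nested cups. Let $t$ be the closed path
that goes out along $t''$ and returns along $t'$. Then
\begin{equation}\label{eq:bend}
X^\flat(t)=X_{t',t''}\prod_{k=1}^nc(t'_{k-1},t'_k).
\end{equation}

\begin{theorem}\label{thm:full}
In type $C$, the homomorphism $\aW_n\to E_n$ is surjective.
\end{theorem}

\begin{proof}
There are no loops, so $D_{2n}(0)$ has a basis of tangles by Proposition
\ref{prop:leaves}. Hence $E_n$ consists of tangles, and Theorem \ref{thm:GH}
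applies.
\end{proof}

\section{Soergel bimodules and simple modules}\label{sec:soergel}

Fix a ring homomorphism $\theta:S\to\kk$, and write $q$ also for $\theta(q)$.
The \emph{residue} of an edge is the image of its value under $\theta$.

\subsection{The reflection group}
Let $\cW$ be the group generated by the $\sigma_\alpha$ with $\theta(\alpha)=0$.
By (W1) it preserves residues, and so by (W2) it permutes the walls of these
roots. Choose an alcove of this arrangement whose closure $\mathfrak a$ contains
$0$. By \cite[V.3]{Bo}, $\cW$ is a Coxeter group generated by the reflections in
the walls of $\mathfrak a$, the set $\mathfrak a$ is a fundamental domain, and
each stabilizer $\cW_b$ is generated by reflections.

Let $R=\kk[\tau_1,\dots,\tau_N]$, with its usual grading, and let $Q$ be its
fraction field. The group $\cW$ acts on $R$ through its linear parts, which are
signed permutations. For a step $s=\pm\eps_i$ put $\tau_s=\pm\tau_i$, and put
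$\tau_0=0$.

Translations act trivially on $R$, so we use Abe's form of Soergel's theory. An
object is a graded $R$--bimodule $X$ together with a decomposition
$Q\otimes_RX=\bigoplus_{w\in\cW}X^w$, such that $xf=w(f)x$ for $x\in X^w$.
Morphisms must respect the decomposition. \emph{Soergel bimodules} are the
direct summands of sums of shifted tensor products of the bimodules
$R\otimes_{R^\sigma}R$, for simple reflections $\sigma$. Since $p$ is odd, the
finite standard dihedral subgroups of $\cW$ act reflection faithfully, and the
following theorem applies.

\begin{theorem}[Abe \cite{Ab1}]\label{thm:abe}
Up to shift, the indecomposable Soergel bimodules are indexed by $\cW$. The
bimodule $B_w$ satisfies $\dim_QB_w^w=1$, and $B_w^x=0$ unless $x\le w$. The
category is equivalent to the Hecke category of \cite{EW}.
\end{theorem}

The characters of the $B_w$ form the $p$--canonical basis \cite{JW}. Thus
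$\dim_QB_w^x$ is the value at $1$ of the $p$--Kazhdan--Lusztig polynomial
$\ph_{x,w}$.

\begin{definition}
Let $\mu,\xi\in\Z^N$. If they lie in different $\cW$--orbits, put
$\ph_{\mu,\xi}=0$. Otherwise write $\mu=xb$ and $\xi=wb$, with $b\in\mathfrak a$
and with $x,w\in\cW$ as long as possible, and put
$\ph_{\mu,\xi}=\ph_{x,w}(1)$.
\end{definition}

\subsection{Singular Soergel bimodules}
If $b\in\Z^N$, then (W2) shows that $\cW_b$ consists of all signed permutations
of the non--zero steps at $b$ that preserve residues. It is a product of
symmetric and hyperoctahedral groups, the latter acting on the coordinates with
$\theta(z_iq^{2b_i})=\pm1$. We shall also use the midpoint $c$ of an edge from
$b$ that crosses a wall of kind (c), with reflection $\sigma\in\cW$. There
$\cW_c=(\cW_b\cap\cW_c)\times\langle\sigma\rangle$, which is again a product of
this form. Only these two sorts of points occur below.

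For such points $b,c\in\mathfrak a$, let $R^b$ and $R^{b,c}$ be the invariants of
$\cW_b$ and of $\cW_b\cap\cW_c$. Since $p$ is odd, $R$ is free over these rings,
and it is a Frobenius extension of $R^b$ whose trace is the Demazure operator of
the longest element of $\cW_b$ \cite{De}.

An \emph{object of type $b$} is a graded $(R,R^b)$--bimodule $X$, free of finite
rank over $R$, with a decomposition $Q\otimes_RX=\bigoplus_{\mu\in\cW b}X^\mu$
such that $f\in R^b$ acts on $X^{wb}$ as $w(f)$. A morphism is an $R$--linear map
that respects the decomposition; it is automatically a bimodule map. The
bimodule $X^+=X\otimes_{R^b}R$ is an object of Abe's category, with
$(X^+)^w\cong X^{wb}$. We call $X$ \emph{singular Soergel} if $X^+$ is a Soergel
bimodule. The next lemma is standard (compare \cite{Wi,Ab2}), and we include its
short proof.

\begin{lemma}\label{lem:singular}\
\begin{enumerate}
\item The object $R$ of type $b$, concentrated at $b$, is singular Soergel.
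\item If $X$ is singular Soergel of type $b$, then $X\otimes_{R^b}R^{b,c}$ is
singular Soergel of type $c$.
\item Let $X$ be an indecomposable singular Soergel object of type
$b\in\Z^N$. There is a unique $\xi\in\cW b$ with $\dim_QX^\mu=\ph_{\mu,\xi}$ for
all $\mu$, and $\xi$ determines $X$ up to shift. We write $X=X_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y$ be the Bott--Samelson bimodule of a reduced word for the longest
element of $\cW_b$. The natural map $R\otimes_{R^b}R\to Y$ is a homomorphism of
commutative Frobenius $R$--algebras that preserves the traces. Its adjoint is
therefore a left inverse and a bimodule map. Both maps respect the
decompositions, since $\cW_b$ acts faithfully on $R$.

(2) As $R$ is free over $R^{b,c}$, the object
$X\otimes_{R^b}R^{b,c}\otimes_{R^c}R$ is a summand of
$X^+\otimes_R(R\otimes_{R^c}R)$. Now use (1).

(3) Regarded as an object of type $b$, $X^+$ is a sum of shifts of $X$.
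Adjunction then gives $\End(X^+)=\End(X)\otimes_{R^b}R$, which is a graded local
ring. So $X^+$ is a shift of some $B_w$. Its support is a union of cosets
$x\cW_b$, so $w$ is longest in its coset, and we take $\xi=wb$. By the
Krull--Schmidt theorem, $X^+$ determines $X$ up to shift.
\end{proof}

For $\bm i\in(\kk^\times)^n$, consider the paths with residue sequence $\bm i$.
Let $\eta_k$ be the function that sends such a path to $\tau_s$, where $s$ is
its $k$--th step. Let $X(\bm i)$ be the graded $R$--algebra of functions on these
paths generated by $\eta_1,\dots,\eta_n$. We decompose $Q\otimes_RX(\bm i)$
according to the endpoints of the paths.

\begin{proposition}\label{prop:soergel}
Each non--zero $X(\bm i)$ is a singular Soergel object.
\end{proposition}

\begin{proof}
For $n=0$ this is Lemma \ref{lem:singular}(1). Suppose that
$X=X(i_1,\dots,i_{n-1})$ is singular Soergel of type $b$, and let $\Sigma$ be the
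set of steps of residue $i_n$ at $b$. Since $\cW$ preserves residues,
\[
X(\bm i)=X\otimes_{R^b}Z,\qquad Z=R^b[\eta]\Big/\Bigl(\prod_{s\in\Sigma}(\eta-\tau_s)\Bigr).
\]
The non--zero steps in $\Sigma$ form a single $\cW_b$--orbit.

\emph{Case 1: $0\notin\Sigma$.} By (W3), no edge with step in $\Sigma$ crosses a
wall of $\cW$, since a crossing edge has residue $1$ and occurs only in type
$B$. So we can choose $s\in\Sigma$ with $c=b+s\in\mathfrak a$. The stabilizer of
$s$ in $\cW_b$ is $\cW_b\cap\cW_c$. It is obtained by lowering the rank of one
symmetric or hyperoctahedral factor by one. By the fundamental theorem on
symmetric polynomials, $\eta\mapsto\tau_s$ is an isomorphism $Z\to R^{b,c}$.
Apply Lemma \ref{lem:singular}(2).

\emph{Case 2: $\Sigma=\{0,s_1,\dots,s_m\}$.} If $m=0$, then $X(\bm i)=X$.
Otherwise we may assume that $c=b+s_1/2$ lies in $\mathfrak a$. Apply Lemma
\ref{lem:singular}(2) twice, from $b$ to $c$ and back. The result is
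$X\otimes_{R^b}Z'$, where
\[
Z'=R^b[\eta',\eta'']\Big/\Bigl(\prod_{j=1}^m(\eta'-\tau_{s_j}),\ \eta''^2-\eta'^2\Bigr).
\]
The component $\eta''=\eta'=\tau_{s_j}$ ends at $b+s_j$, and the components with
$\eta''=-\eta'$ end at $b$. Put $\eta=(\eta'+\eta'')/2$ and
$\chi=(\eta'-\eta'')/2$, so that $\eta\chi=0$. The algebra $Z'$ has the basis
$\eta'^a,\eta\eta'^a$ ($0\le a<m$), and hence the basis
\[
1,\eta,\dots,\eta^m,\quad\chi,\dots,\chi^{m-1}.
\]
The powers of $\eta$ span a copy of $Z$. Over $Q$ they span the functions that
are constant on the components ending at $b$, while the positive powers of
$\chi$ are supported on those components. So this splitting respects the
decomposition by endpoints, and $X(\bm i)$ is a summand of $X\otimes_{R^b}Z'$.
\end{proof}

\subsection{Completion}
Let $\hS=\kk[[\tau_1,\dots,\tau_N]]$, with maximal ideal $\mathfrak m$, and let
$\ord$ be the $\mathfrak m$--adic valuation. Map $S$ to $\hS$ by
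\[
q\mapsto\theta(q),\qquad z_i\mapsto\theta(z_i)\,\frac{1+\tau_i}{1-\tau_i}.
\]
The difference of two values at one point becomes a unit or has order exactly
$1$. All denominators in Section \ref{sec:model} remain non--zero. So tangles act
on the $\hS$--algebra $\widehat\cB_n$ of $\hS$--valued functions generated by the
$y_k^{\pm1}$. The $f_t$ remain linearly independent, so the stalks of
$\widehat\cB_n$ and their duals are obtained from $M_n(\mu)$ and $D_n(\mu)$ by
extension of scalars. Let $\widehat E_n$ be the algebra of endomorphisms of
$\widehat\cB_n$ that respect endpoints. As before, it is isomorphic to
$\hS\otimes_SD_{2n}(0)$ by \eqref{eq:bend}.

By Hensel's lemma, $\widehat\cB_n$ contains the characteristic function
$1_{\bm i}$ of the paths with residue sequence $\bm i$. On these paths
$y_k=i_k(1+\eta_k)/(1-\eta_k)$. Since $p$ is odd, we obtain
\begin{equation}\label{eq:complete}
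\widehat\cB_n=\hS\otimes_R\bigoplus_{\bm i}X(\bm i),\qquad
\widehat E_n=\hS\otimes_R\End\Bigl(\bigoplus_{\bm i}X(\bm i)\Bigr).
\end{equation}

In type $B$ we have not produced tangle leaves for paths with loops. They are
not needed when the residue $1$ has large multiplicity.

\begin{definition}\label{def:stable}
In type $C$, every $\theta$ is called \emph{$n$--stable}. In type $B$, $\theta$
is \emph{$n$--stable} if there are a constant $C\ge0$ and a function
$v:\kk^\times\to\Q_{\ge0}$, with $v(i)=v(i\inv)=v(q^2i)$, such that:
\begin{enumerate}
\item for $|\mu|\le n$, the multiplicity of each $i$ as a root of
$\theta(F_\mu)$ differs from $v(i)$ by at most $C$;
\item $v(1)>2C'$, where $C'=n(2C+2n+1)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:radical}
If $\theta$ is $n$--stable, then $\aW_n$, taken over $\hS$, maps onto
$\widehat E_n/\rad\widehat E_n$.
\end{proposition}

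\begin{proof}
By Proposition \ref{prop:leaves} and Theorem \ref{thm:GH}, it suffices to show
that each $t\in\cP_{2n}(0)$ containing a loop has a leaf that corresponds to an
element of the radical. So we may assume that the type is $B$.

For a path $t$ with residue sequence $\bm i$, put $v(t)=\sum_kv(i_k)$, and let
$l(t)$ be its number of loops. For $t\in\cP_{2n}(0)$, the order of $f_t(t)$ is
the number of factors of $f_t$ that are not units at $t$. A step that decreases
the norm contributes at most $v(i_k)+C$ such factors. Any other step contributes
at most $n$, since a point $\mu$ with $|\mu|\le n$ has at most $n$ neighbors of
smaller norm. In each coordinate, half of the steps decrease the norm, and $v$
is constant on the residues of the steps. Therefore
\begin{equation}\label{eq:order}
\ord f_t(t)\le\tfrac12v(t)-\tfrac12l(t)\,v(1)+nC+2n^2.
\end{equation}

The functions $1_{\bm i}f_t$, where $\bm i$ is the residue sequence of $t$, form
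a basis of the completed stalk at $0$. A factor of $f_t$ that is a non--unit at
$t$ is a non--unit at every path with the same residues. So the matrix of values
of the functions $1_{\bm i}f_t/f_t(t)$ is unitriangular, with entries of
non--negative order, and the same holds for its inverse. The dual basis
consequently consists of leaves $\varphi_t$ that are supported on paths with the
residues of $t$, and whose coefficients have order at least $-\ord f_t(t)$.

Let $X\in\widehat E_n$ satisfy $X^\flat=\varphi_t$. For an edge of residue $i$
starting at $\mu$, with $|\mu|\le n$, we have $-\ord c(\mu,\nu)\ge v(i)-C-1$. So
\eqref{eq:bend} and \eqref{eq:order} give
\[
\ord X_{t',t''}\ge\tfrac12\bigl(v(t')-v(t'')\bigr)+\tfrac12l(t)\,v(1)-C'.
\]
These elements $X$ span $\widehat E_n$. Thus every $Y\in\widehat E_n$ satisfies
the same inequality without the term in $l(t)$. Now suppose that $t$ has a loop.
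Then $l(t)\ge2$, because $l(t)$ is even, and so
\[
\ord(XY)_{t',t''}>\tfrac12\bigl(v(t')-v(t'')\bigr).
\]
All principal minors of $XY$ therefore have positive order. By the
Cayley--Hamilton theorem, $XY$ is nilpotent modulo $\mathfrak m\widehat E_n$.
This holds for all $Y$, so $X\in\rad\widehat E_n$.
\end{proof}

\subsection{Simple modules}
Let $\Xi_n$ be the set of $\xi\in\Z^N$ such that a shift of $X_\xi$ is a summand
of $\bigoplus_{\bm i}X(\bm i)$. Write $M_n(\mu)_\kk=\kk\otimes_SM_n(\mu)$.

\begin{theorem}\label{thm:affine}
Suppose that $\theta$ is $n$--stable. There are pairwise non--isomorphic simple
$\aW_n$--modules $L_n(\xi)$ over $\kk$, for $\xi\in\Xi_n$, such that in the
Grothendieck group
\[
[M_n(\mu)_\kk]=\sum_{\xi\in\Xi_n}\ph_{\mu,\xi}\,[L_n(\xi)]\qquad(\mu\in\Z^N).
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:soergel} and \eqref{eq:complete}, $\widehat\cB_n$ is a
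direct sum of completions of objects $X_\xi$. Their endomorphism rings are
completions of graded local rings, and so are local. Different $\xi$ give
different functions $\mu\mapsto\ph_{\mu,\xi}$, and hence non--isomorphic
completions. Thus the simple $\widehat E_n$--modules $L_n(\xi)$ are indexed by
$\Xi_n$.

Let $\epsilon\in\widehat E_n$ be the projection onto one copy of the completion
of $X_\xi$. The multiplicity of $L_n(\xi)$ in $M_n(\mu)_\kk$ is
$\dim\epsilon M_n(\mu)_\kk$. Since $\hS\otimes_SM_n(\mu)$ is free, this is the
rank of $\epsilon$ on that module, which is $\dim_QX_\xi^\mu=\ph_{\mu,\xi}$. By
Proposition \ref{prop:radical}, the $L_n(\xi)$ remain simple and pairwise
non--isomorphic over $\aW_n$.
\end{proof}

\section{Decomposition numbers of cyclotomic BMW algebras}\label{sec:main}

\subsection{Admissibility and cell modules}
We use admissibility in the form given by Rui and Xu \cite{RX}; see \cite{Go}
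for its equivalence with the condition used in \cite{GHM1,WY}. The parameters
are \emph{admissible} if
\begin{equation}\label{eq:admissible}
\kappa\sum_{j\ge0}\delta_jT^{-j}-\frac{\kappa T^2}{T^2-1}+\rho\inv
=\frac{\rho\,P(T)}{T^2-1}\prod_{i=1}^r\frac{T-u_i\inv}{T-u_i},
\end{equation}
where the pair $\bigl(\rho/(u_1\cdots u_r),\,P(T)\bigr)$ is
\[
\begin{cases}
(-q,\ T^2-q^{-2})\ \text{ or }\ (q\inv,\ T^2-q^2)&\text{if $r$ is even},\\
(\pm1,\ T^2\pm\kappa T-1)&\text{if $r$ is odd}.
\end{cases}
\]
An \emph{up--down tableau} is a sequence of $r$--multipartitions that starts with
the empty one and adds or removes one box at each step.

\begin{theorem}[\cite{RX,RSi}]\label{thm:cell}
For admissible parameters, $W_{n,r}$ is cellular, compatibly with change of
ground ring. Its cell modules $\Delta_n(\bla)$ are indexed by the
$r$--multipartitions of $n,n-2,\dots$. The module $\Delta_n(\bla)$ has a basis
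indexed by the up--down tableaux of length $n$ ending at $\bla$, and the $y_k$ act
triangularly on it. If the $k$--th step adds the box in row $a$ and column $c$ of
component $i$, the diagonal entry of $y_k$ is $u_iq^{2(c-a)}$. If it removes that
box, the entry is the inverse.
\end{theorem}

The \emph{character} $\ch M$ of a finite dimensional module is the formal sum of
the joint generalized eigenvalues of $(y_1,\dots,y_n)$, counted with
multiplicity.

\subsection{Paired parameters}
From now on the parameters lie in $\kk$ and are admissible, and $q^2$ has finite
order $\ell\ge2$.

\begin{definition}\label{def:paired}
The parameters are \emph{paired} if $u_{2j-1}u_{2j}\in q^{2\Z}$ for
$1\le j\le h=\lfloor r/2\rfloor$, and one of the following holds.
\begin{enumerate}
\item[(C0)] $r$ is even and $\rho=-q\,u_1\cdots u_r$.
\item[(C1)] $r$ is odd, $\rho=-u_1\cdots u_r$, and $u_r\in q^{2\Z+1}$.
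\item[(B)] $r$ is odd, $\ell$ is even, $\rho=u_1\cdots u_r$, $u_r\in q^{2\Z}$,
and no $u_i$ lies in $q^{2\Z+1}$.
\end{enumerate}
\end{definition}

Two substitutions give an isomorphic algebra. Replacing $y_1$ by $-y_1$ changes
the signs of the $u_i$. Replacing $q$ by $-q\inv$ leaves the relations as they
are. The classes of the cell modules are specializations of the generic simple
modules, so the second substitution only transposes their labels.

\begin{lemma}\label{lem:paired}
If \eqref{eq:orbit} holds, then the parameters are paired after these
substitutions.
\end{lemma}

\begin{proof}
Condition \eqref{eq:orbit} is preserved by both substitutions. For even $r$, the
second one exchanges the two admissible values of $\rho$, so we reach (C0). For
odd $r$, use the first one to make $\rho=-u_1\cdots u_r$. If
$u_r\in\pm q^{2\Z+1}$, we reach (C1), using the second substitution if
necessary. If not, then $u_r\in\pm q^{2\Z}$, and $\ell$ is even because
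$q^\ell=\pm1$. Then $-1\in q^{2\Z}$ and $q\notin q^{2\Z}$, and another change of
sign gives (B).
\end{proof}

\subsection{The base point}\label{subsec:base}
Fix $n\ge1$ and paired parameters. Choose integers $N_j>n$ with
\[
u_{2j-1}u_{2j}=q^{2N_j}\qquad(1\le j\le h).
\]
In case (C1) choose also $N_0>n$ with $u_r=q^{2N_0+1}$. In case (B) choose
$N_0>\ell n(6n+2r+3)$ with $u_r=q^{2N_0}$. Let $N$ be the sum of the chosen
integers. Cut the coordinates into consecutive \emph{segments} of sizes
$N_1,\dots,N_h$, followed for odd $r$ by a \emph{final segment} of size $N_0$.
We use the model of type $B$ in case (B), and of type $C$ otherwise.

Let $A$ be the local ring of $\kk[\bm q,\bm u_1,\bm u_3,\dots,\bm u_{2h-1}]$ at
the point $(q,u_1,u_3,\dots,u_{2h-1})$, and let $K$ be its fraction field. Define
the remaining $\bm u_i\in A$ by the equations above, with $\bm q$ in place of
$q$. Map $S$ to $A$ as follows: $q$ goes to $\bm q$, the $a$--th variable of the
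$j$--th segment goes to $\bm u_{2j-1}\bm q^{1-2a}$, and the $a$--th variable of
the final segment goes to $\bm u_r\bm q^{1-2a}$. Let $\theta$ be the composite
$S\to A\to\kk$, and let $\cW$ be its reflection group.

\begin{lemma}\label{lem:base}
The map $S\to A$ carries the parameters $\rho$ and $\delta_j$ of the path model
to the admissible parameters for $\bm u_1,\dots,\bm u_r$ that lift the given
ones. The homomorphism $\theta$ is $n$--stable.
\end{lemma}

\begin{proof}
In case (B) the map is well defined: $\theta(z_i)\notin q^{2\Z}=-q^{2\Z}$, so the
inverted elements $z_iq^{2k}+1$ become units.

Apply Lemma \ref{lem:bubble} with $\mu=0$. The factors from the $j$--th segment
telescope to the factors for $\bm u_{2j-1}$ and $\bm u_{2j}$ in
\eqref{eq:admissible}. In case (B) the final segment gives the factor for
$\bm u_r$. In case (C1) it gives that factor times $(T-\bm q)/(T-\bm q\inv)$,
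which turns $T^2-\bm q^{-2}$ into $T^2-\kappa T-1$. In each case the value of
$\rho$ is the one in Definition \ref{def:paired}.

In case (B), the roots of $\theta(F_0)$ consist of $1$ and of $r$ geometric
progressions with ratio $q^2$. The $j$--th segment gives two progressions of
length $N_j$ in mutually inverse orbits, and the final segment gives one of
length $2N_0$ in $q^{2\Z}$. Let $\ell\,v(i)$ be the total length of the
progressions in the orbit of $i$. A step changes at most two roots, so
Definition \ref{def:stable}(1) holds with $C=r+1+2n$. Then $C'=n(6n+2r+3)$, and
$v(1)\ge2N_0/\ell>2C'$.
\end{proof}

\begin{remark}
If all $u_i$ lie in $q^{2\Z+1}$, then $\cW$ has type $\widetilde C_N$ for even
$\ell$ and $\widetilde B_N$ for odd $\ell$. If $\ell$ is even and all $u_i$ lie in
$q^{2\Z}$, then $\cW$ has type $\widetilde D_N$ for even $r$ and $\widetilde B_N$
for odd $r$.
\end{remark}

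Let $\cWg\subseteq\cW$ be generated by the reflections whose roots vanish in
$K$. It is the product of the symmetric groups of the $h$ segments and, for odd
$r$, the hyperoctahedral group of the final segment. It acts by
$\mu\mapsto w(\mu+\varrho)-\varrho$. Here the $a$--th entry of $\varrho$ is $-a$
in the first $h$ segments. In the final segment it is $N_0+1-a$ in case (C1) and
$N_0+\frac12-a$ in case (B). We write this action as $w\mu$.

Call $\mu\in\Z^N$ \emph{dominant} if it lies in the open chamber of $\cWg$ that
contains $0$. This means that $\mu$ is weakly decreasing on each segment and
non--negative on the final one. To a multipartition $\bla$ of size at most $n$ we
attach the dominant point $\la$ whose $j$--th segment is
\[
\bigl(\la^{(2j-1)}_1,\la^{(2j-1)}_2,\dots,0,\dots,-\la^{(2j)}_2,-\la^{(2j)}_1\bigr)
\]
and whose final segment is $\la^{(r)}$, padded with zeros. In this way up--down
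tableaux of length $n$ correspond to paths of length $n$ through dominant
points, without loops. The values of such a path in $A$ are the diagonal entries
in Theorem \ref{thm:cell}.

\subsection{Cell modules as alternating sums}

\begin{proposition}\label{prop:weyl}
In the Grothendieck group of finite dimensional $\aW_n$--modules over $\kk$,
\[
[\Delta_n(\bla)]=\sum_{w\in\cWg}\sgn(w)\,[M_n(w\la)_\kk].
\]
\end{proposition}

\begin{proof}
All of these modules are specializations of modules that are free over $A$. An
identity between their classes over $K$ gives an identity between products of
characteristic polynomials. This specializes to $\kk$, where the Brauer--Nesbitt
theorem applies. So it suffices to prove the formula over $K$. Let $V$ denote its
right side.

\emph{Step 1: every simple module $L$ with non--zero coefficient in $V$ is a
$W_{n,r}$--module.} Over $K$, the $\bm u_i$ are simple roots of $F_0$. They are
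the values of the edges from $0$ to the dominant neighbors other than $0$. Since
$F_0(y_1)=0$, it is enough to show that no other root $x$ of $F_0$ is an
eigenvalue of $y_1$ on $L$.

There are two possibilities for $x$. It may be the value of a single edge, which
ends on the wall of a simple reflection $\sigma$ of $\cWg$. Or else the type is
$B$ and $x=1$ is the value of the two edges $(0,0)$ and $(0,\sigma0)$, where
$\sigma$ is the sign change in the last coordinate. In both cases
\[
(0,t_1,\dots,t_n)\longmapsto(0,\sigma t_1,\dots,\sigma t_n)
\]
is a bijection from the paths with first value $x$ that end at $\mu$ to those
that end at $\sigma\mu$. By Proposition \ref{prop:stalk}(1), the generalized
$x$--eigenspaces of $y_1$ on $M_n(\mu)_K$ and $M_n(\sigma\mu)_K$ have the same
dimension. By Proposition \ref{prop:stalk}(2), one of these two modules is a
quotient of the other. So a simple module on which $y_1$ has the eigenvalue $x$
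occurs equally often in both. Pairing $w$ with $\sigma w$ shows that its
coefficient in $V$ is zero.

\emph{Step 2: $\ch V=\ch\Delta_n(\bla)$.} Put
$\chi_m(\mu)=\sum_w\sgn(w)\ch M_m(w\mu)_K$. Since $\cWg$ preserves the values in
$K$,
\[
\chi_m(\mu)=\sum_\nu\chi_{m-1}(\nu)*y(\nu,\mu),
\]
where $\nu$ runs over the neighbors of $\mu$ and $*$ denotes concatenation. The
function $\chi_m$ is alternating under $\cWg$, so it vanishes on the walls. Let
$\mu$ be dominant. Its neighbors are dominant or lie on a wall, with one
exception: in type $B$, if $\mu_N=0$, the neighbor $\mu-\eps_N$ is a reflection
of $\mu$. Its term cancels the term of the loop.

By induction, $\chi_m(\mu)$ is the sum of the value sequences of the dominant
paths to $\mu$ that have loops only at points with non--zero last coordinate.
Since $N_0>n$, no dominant path of length $n$ reaches such a point. So
$\chi_n(\la)$ is the sum over up--down tableaux, as in Theorem \ref{thm:cell}.

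\emph{Step 3.} A dominant point lies on no wall of $\cWg$, so its edges other than
the loop have distinct values in $K$. Hence distinct up--down tableaux have
distinct value sequences. Every simple $W_{n,r}$--module is a composition factor
of a cell module. Therefore, over $K$, the characters of the simple
$W_{n,r}$--modules have disjoint supports and are linearly independent. Steps 1
and 2 now give $V=[\Delta_n(\bla)]$.
\end{proof}

\subsection{The main theorem}
The matrix $(\ph_{\mu,\xi})$ is unitriangular for the Bruhat order, and each of
its columns has finite support. So there is a unique finitely supported function
$d_n:\Z^N\to\Z$ with
\begin{equation}\label{eq:dim}
\sum_\xi\ph_{\mu,\xi}\,d_n(\xi)=|\cP_n(\mu)|\qquad(\mu\in\Z^N).
\end{equation}

\begin{theorem}\label{thm:main}
Let $\kk$ be algebraically closed of odd characteristic $p$. Let $W_{n,r}$ be a
cyclotomic BMW algebra over $\kk$ with admissible, paired parameters, where $q^2$
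has finite order $\ell\ge2$. Define $N$, $\cW$, $\cWg$ and $\bla\mapsto\la$ as in
Section \ref{subsec:base}.
\begin{enumerate}
\item $\Xi_n=\{\xi:d_n(\xi)\ne0\}$. For $\xi\in\Xi_n$, the simple $\aW_n$--module
$L_n(\xi)$ has dimension $d_n(\xi)$. The characters of these modules are
determined by the equations
\[
\sum_{\xi\in\Xi_n}\ph_{\mu,\xi}\,\ch L_n(\xi)
=\sum_{t\in\cP_n(\mu)}\bigl(\theta y_1(t),\dots,\theta y_n(t)\bigr).
\]
\item For every cell module $\Delta_n(\bla)$ and every $\xi\in\Xi_n$,
\begin{equation}\label{eq:main}
[\Delta_n(\bla):L_n(\xi)]=\sum_{w\in\cWg}\sgn(w)\;\ph_{w\la,\,\xi}.
\end{equation}
\item The $L_n(\xi)$, $\xi\in\Xi_n$, for which \eqref{eq:main} is non--zero for
some $\bla$ form a complete set of pairwise non--isomorphic simple
$W_{n,r}$--modules.
\end{enumerate}
In particular, this determines the decomposition matrix and the simple
characters for all admissible parameters that satisfy \eqref{eq:orbit}.
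\end{theorem}

\begin{proof}
By Lemma \ref{lem:base}, Theorem \ref{thm:affine} applies to the affine algebra
of which $W_{n,r}$ is a quotient. Taking dimensions and characters there, and
using Proposition \ref{prop:stalk}(1), gives (1). Substituting Theorem
\ref{thm:affine} into Proposition \ref{prop:weyl} shows that every composition
factor of $\Delta_n(\bla)$ is some $L_n(\xi)$, with the multiplicity
\eqref{eq:main}. This proves (2). It also proves (3), since the simple
$W_{n,r}$--modules are exactly the composition factors of the cell modules. The
last assertion follows from Lemma \ref{lem:paired}.
\end{proof}

\begin{remark}
The decomposition matrix of a cellular algebra is unitriangular. So the
Kleshchev multipartition that labels $L_n(\xi)$ in \cite{RSi} can be read off
from \eqref{eq:main}: it is the smallest $\bla$, in the cell order, whose entry
is non--zero.
\end{remark}

\begin{corollary}
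Suppose that the parameters are paired and that $u_i=q^{a_i}$ with $a_i\in\Z$.
For given $n$, the decomposition matrix of $W_{n,r}$ depends only on $p$, the
order of $q$, the integers $a_i$, and the case in Definition \ref{def:paired}.
\end{corollary}

\begin{proof}
These data determine the possible $N_j$ and the roots that vanish under
$\theta$. Hence they determine both \eqref{eq:dim} and \eqref{eq:main}.
\end{proof}

\begin{corollary}
Suppose that $\rho$ and the $\delta_j$ come from paired parameters in case
{\rm(C0)} or {\rm(C1)}. Then Theorem \ref{thm:main} gives the character of every
finite dimensional simple module of the affine algebra $\aW_n$.
\end{corollary}

\begin{proof}
For each root $u$ of the characteristic polynomial of $y_1$ on the module, taken
with multiplicity, adjoin the pair $(u,u\inv)$ to the front of the list of
parameters. The list remains paired, equation \eqref{eq:admissible} is unchanged,
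and the module factors through the new cyclotomic quotient.
\end{proof}

\section{Remarks on the degenerate algebras}

The affine Nazarov--Wenzl algebra \cite{Na} is generated by the Brauer algebra,
with its generators $s_i$ and $e_i$, and by commuting elements $x_1,\dots,x_n$.
Its relations include
\[
x_{i+1}s_i-s_ix_i=1-e_i,\qquad e_i(x_i+x_{i+1})=0,\qquad e_1x_1^je_1=\omega_je_1.
\]
It is obtained from the affine Brauer category just as in Theorem \ref{thm:GH}
\cite{RSo2}. The cyclotomic quotient by $\prod_i(x_1-u_i)$ was studied in
\cite{AMR}. The admissibility condition is
\begin{equation}\label{eq:AMR}
\sum_{j\ge0}\omega_jT^{-j}+T-\tfrac12
=\Bigl(T-\tfrac{(-1)^r}2\Bigr)\prod_{i=1}^r\frac{T+u_i}{T-u_i}.
\end{equation}
When it holds and $2$ is invertible, Theorem \ref{thm:cell} is valid with
diagonal entries $\pm(u_i+c-a)$ \cite{AMR,GG}.

Suppose that $u_{2j-1}+u_{2j}\in\mathbb F_p$ for $j\le h$, and that
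$u_r\in\mathbb F_p$ if $r$ is odd. This is the case whenever all the $u_i$ lie in
$\mathbb F_p$. Choose integers $N_j>n$ such that, in $\kk$,
\[
N_j=-u_{2j-1}-u_{2j}\quad(1\le j\le h),\qquad N_0+\tfrac12=-u_r\quad(r\text{ odd}).
\]
Let $\zeta\in\kk^N$ have $a$--th entry $\frac12-a-u_{2j-1}$ in the $j$--th
segment, and $\frac12-a-u_r$ in the final segment. Let $\cW$ be generated by the
reflections in the hyperplanes
\[
\mu_i\pm\mu_j=k\ \text{ with }\ \zeta_i\pm\zeta_j+k=0,\qquad
\mu_i=k\ \text{ with }\ \zeta_i+k=0,
\]
where $k\in\Z$. If all $u_i$ lie in $\mathbb F_p$, then $\cW$ has type
$\widetilde B_N$. Define $\cWg$, the map $\bla\mapsto\la$, and $d_n$ as in cases
(C0) and (C1), using paths without loops.

\begin{theorem}\label{thm:degenerate}
Consider the cyclotomic Nazarov--Wenzl algebra over $\kk$ with admissible
parameters as above. There are pairwise non--isomorphic simple modules
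$L_n(\xi)$ of the affine algebra, of dimension $d_n(\xi)$, indexed by the $\xi$
with $d_n(\xi)\ne0$. They include all simple modules of the cyclotomic algebra,
and
\[
[\Delta_n(\bla'):L_n(\xi)]=\sum_{w\in\cWg}\sgn(w)\;\ph_{w\la,\,\xi},
\]
where $\bla'$ is obtained by transposing each component of $\bla$.
\end{theorem}

\begin{proof}
We use the model of type $C$, and list the changes section by section.

\emph{Section \ref{sec:model}.} Take $S=\Z[\frac12][z_1,\dots,z_N]$, and put
\[
y(\mu,\mu\pm\eps_i)=\tfrac12\pm(z_i+\mu_i),\qquad c(\mu,\nu)=1/F_\mu'(y).
\]
Let $gf=f+b\,(f^*-f)$ on pieces that are not closed, where $f^*(t)=f(t^*)$ and
$b=1-(y_2-y_1)\inv$. On closed pieces let
$g_{y,y'}=(e_{y,y'}-\delta_{y,y'})/(y+y')$.

These operators are limits of the earlier ones. Replace $q$ by $\exp(\hbar/2)$
and $z_i$ by $\exp(\hbar z_i)$, so that each old value is $\exp(\hbar y)$ with $y$
the new value. Multiply caps by $\hbar^{2N-1}$, divide cups by the same factor,
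and let $\hbar\to0$. Proposition \ref{prop:relations} then shows that $s_i=-g_i$
and $x_i=-y_i$, with the cups and caps, satisfy the relations of the affine
Brauer category. Lemma \ref{lem:bubble} becomes \eqref{eq:AMR} for the $2N$
parameters $-y(0,\nu)$. Let $\cB_m$ be generated by the $y_k$, without inverses.
Lemma \ref{lem:integral} is proved as before, from the limits of
\eqref{eq:dot} and of $g1=q$, and from
\[
F_\nu(T)(T-y)(T+y-1)=F_\mu(T)(T-y-1)(T+y).
\]

\emph{Section \ref{sec:full}.} The roots are $z_i\pm z_j+k$ and $z_i+k$, with the
walls (a) and (b). Properties (W1)--(W3) hold because $2$ is invertible. In Lemma
\ref{lem:lift} one has $b(x,y)=(y-x-1)/(y-x)$, and $x+1$ is the value of the edge
that continues a step of value $x$. With $q=1$ in the other formulas, the proofs
are unchanged.

\emph{Section \ref{sec:soergel}.} Put $\theta(z_i)=\zeta_i$, and map $z_i$ to
$\zeta_i+\tau_i$ in $\hS$. Then $y_k=i_k+\eta_k$, which gives
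\eqref{eq:complete}. The hyperoctahedral factor of $\cW_b$ acts on the
coordinates with $\zeta_i+b_i=0$. Only Case 1 of Proposition \ref{prop:soergel}
occurs, and Theorem \ref{thm:affine} follows as before.

\emph{Section \ref{sec:main}.} Let $A=\Z[\frac12][\bm u_1,\bm u_3,\dots,
\bm u_{2h-1}]$, so that $K$ has characteristic zero. Define the other $\bm u_i$
and the map $S\to A$ by the formulas that define the $N_j$ and $\zeta$. The
product in \eqref{eq:AMR} telescopes as in Lemma \ref{lem:base}, and for odd $r$
the final segment changes $T-\frac12$ to $T+\frac12$. Adding the box in row $a$
and column $c$ of component $i$ has $y$--value $-\bm u_i+c-a$, hence $x$--value
$\bm u_i+a-c$. This accounts for the transpose. The proof of Proposition
\ref{prop:weyl} now applies. Since $A\to\kk$ is no longer surjective, one takes
characteristic polynomials of linear combinations of words with indeterminate
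coefficients. The theorem follows as in the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{GHM2}

\bibitem[Ab1]{Ab1} N. Abe, \emph{A bimodule description of the Hecke category},
Compos. Math. \textbf{157} (2021).

\bibitem[Ab2]{Ab2} N. Abe, \emph{On one-sided singular Soergel bimodules},
arXiv:2004.09014.

\bibitem[Ar]{Ar} S. Ariki, \emph{On the decomposition numbers of the Hecke
algebra of $G(m,1,n)$}, J. Math. Kyoto Univ. \textbf{36} (1996).

\bibitem[AMR]{AMR} S. Ariki, A. Mathas and H. Rui, \emph{Cyclotomic
Nazarov--Wenzl algebras}, Nagoya Math. J. \textbf{182} (2006).

\bibitem[Bo]{Bo} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres
IV--VI, Hermann, 1968.

\bibitem[BSW]{BSW} J. Brundan, A. Savage and B. Webster, \emph{Brauer and
iquantum categorification}, arXiv:2610.25922.

\bibitem[BWW]{BWW} J. Brundan, W. Wang and B. Webster, \emph{Categorification of
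quasi-split iquantum groups}, arXiv:2505.22929.

\bibitem[CK]{CK} S. Cautis and J. Kamnitzer, \emph{Quantum K-theoretic geometric
Satake}, arXiv:1509.00112.

\bibitem[De]{De} M. Demazure, \emph{Invariants sym\'etriques entiers des groupes
de Weyl et torsion}, Invent. Math. \textbf{21} (1973).

\bibitem[DT]{DT} S. Donkin and R. Tange, \emph{The Brauer algebra and the
symplectic Schur algebra}, Math. Z. \textbf{265} (2010).

\bibitem[ES]{ES} M. Ehrig and C. Stroppel, \emph{Nazarov--Wenzl algebras, coideal
subalgebras and categorified skew Howe duality}, Adv. Math. \textbf{331} (2018).

\bibitem[El]{El} B. Elias, \emph{Light ladders and clasp conjectures},
arXiv:1510.06840.

\bibitem[EL]{EL} B. Elias and I. Losev, \emph{Modular representation theory in
type A via Soergel bimodules}, arXiv:1701.00560.

\bibitem[EW]{EW} B. Elias and G. Williamson, \emph{Soergel calculus}, Represent.
Theory \textbf{20} (2016).

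\bibitem[Fi]{Fi} P. Fiebig, \emph{The combinatorics of Coxeter categories},
Trans. Amer. Math. Soc. \textbf{360} (2008).

\bibitem[GR]{GR} M. Gao and H. Rui, \emph{Decomposition numbers of cyclotomic
Brauer algebras over the complex field, I}, with an appendix by W. Xiao,
arXiv:2502.00420.

\bibitem[GRS1]{GRS1} M. Gao, H. Rui and L. Song, \emph{A basis theorem for the
affine Kauffman category and its cyclotomic quotients}, arXiv:2006.09626.

\bibitem[GRS2]{GRS2} M. Gao, H. Rui and L. Song, \emph{Affine and cyclotomic
Brauer categorification via $\imath$-Kac--Moody $2$-categories: the half-integral
type AIII case}, arXiv:2609.07018.

\bibitem[GRSW]{GRSW} M. Gao, H. Rui, L. Song and J. Wu, \emph{Affine and
cyclotomic Brauer categorification via $\imath$-Kac--Moody $2$-categories: the
integral type AIII case}, arXiv:2610.32589.

\bibitem[Go]{Go} F. M. Goodman, \emph{Comparison of admissibility conditions for
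cyclotomic Birman--Wenzl--Murakami algebras}, J. Pure Appl. Algebra \textbf{214}
(2010).

\bibitem[GG]{GG} F. M. Goodman and J. Graber, \emph{On cellular algebras with
Jucys Murphy elements}, arXiv:0907.3459.

\bibitem[GH]{GH} F. M. Goodman and H. Hauschild, \emph{Affine
Birman--Wenzl--Murakami algebras and tangles in the solid torus}, Fund. Math.
\textbf{190} (2006).

\bibitem[GHM1]{GHM1} F. M. Goodman and H. Hauschild Mosley, \emph{Cyclotomic
Birman--Wenzl--Murakami algebras, I: Freeness and realization as tangle
algebras}, J. Knot Theory Ramifications \textbf{18} (2009).

\bibitem[GHM2]{GHM2} F. M. Goodman and H. Hauschild Mosley, \emph{Cyclotomic
Birman--Wenzl--Murakami algebras, II: Admissibility relations and freeness},
Algebr. Represent. Theory \textbf{14} (2011).

\bibitem[HO]{HO} R. H\"aring-Oldenburg, \emph{Cyclotomic Birman--Murakami--Wenzl
algebras}, J. Pure Appl. Algebra \textbf{161} (2001).

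\bibitem[JW]{JW} L. T. Jensen and G. Williamson, \emph{The $p$-canonical basis
for Hecke algebras}, Contemp. Math. \textbf{683} (2017).

\bibitem[LR]{LR} R. Leduc and A. Ram, \emph{A ribbon Hopf algebra approach to the
irreducible representations of centralizer algebras}, Adv. Math. \textbf{125}
(1997).

\bibitem[Li]{Li} N. Libedinsky, \emph{Sur la cat\'egorie des bimodules de
Soergel}, J. Algebra \textbf{320} (2008).

\bibitem[Lu]{Lu} G. Lusztig, \emph{Equivariant K-theory and representations of
Hecke algebras}, Proc. Amer. Math. Soc. \textbf{94} (1985).

\bibitem[Na]{Na} M. Nazarov, \emph{Young's orthogonal form for Brauer's
centralizer algebra}, J. Algebra \textbf{182} (1996).

\bibitem[OR]{OR} R. Orellana and A. Ram, \emph{Affine braids, Markov traces and
the category $\mathcal O$}, in: Algebraic groups and homogeneous spaces, Tata
Inst. Fund. Res., 2007.

\bibitem[RW]{RW} S. Riche and G. Williamson, \emph{Smith--Treumann theory and the
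linkage principle}, Publ. Math. IH\'ES \textbf{136} (2022).

\bibitem[RSi]{RSi} H. Rui and M. Si, \emph{The representations of cyclotomic BMW
algebras, II}, arXiv:0807.4149.

\bibitem[RSo1]{RSo1} H. Rui and L. Song, \emph{Decomposition matrices of
Birman--Murakami--Wenzl algebras}, J. Algebra \textbf{444} (2015).

\bibitem[RSo2]{RSo2} H. Rui and L. Song, \emph{Affine Brauer category and
parabolic category $\mathcal O$ in types $B$, $C$, $D$}, Math. Z. \textbf{293}
(2019).

\bibitem[RSo3]{RSo3} H. Rui and L. Song, \emph{Decomposition numbers of the
cyclotomic Brauer algebra over the complex field, II}, arXiv:2502.02081.

\bibitem[RX]{RX} H. Rui and J. Xu, \emph{The representations of cyclotomic BMW
algebras}, J. Pure Appl. Algebra \textbf{213} (2009).

\bibitem[WY]{WY} S. Wilcox and S. Yu, \emph{On the freeness of the cyclotomic BMW
algebras: admissibility and an isomorphism with the cyclotomic Kauffman tangle
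algebras}, arXiv:0911.5284.

\bibitem[Wi]{Wi} G. Williamson, \emph{Singular Soergel bimodules}, Int. Math.
Res. Not. IMRN (2011).

\end{thebibliography}

\end{document}
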